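\documentclass[11pt, a4paper]{article}
\usepackage[a4paper, margin=2.5cm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{indentfirst}
\usepackage{amsmath, amssymb, amsthm}
\usepackage[hidelinks]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\Id}{Id}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\HH}{\mathbb H}
\newcommand{\BB}{\mathbb B}
\newcommand{\RP}{\mathbb{RP}}
\newcommand{\Hil}{\mathcal H}
\newcommand{\Cau}{\mathcal C}
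\newcommand{\db}{\bar\partial}
\newcommand{\jz}{\langle z\rangle}

\title{\textbf{A normal form for all smooth Finsler metrics\\ of scalar flag curvature}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We obtain a local normal form for every smooth, strongly convex Finsler metric of scalar flag curvature in dimension $n\ge3$. The metric need not be Randers, reversible or real analytic. Up to an exact $1$-form, it is a weighted ray transform along the solutions of a singular integral equation, and the data are free Schwartz functions of $n$ variables. Conversely, every Finsler metric given by this formula has scalar flag curvature. For the proof we complexify the geodesics passing near a point, show that the resulting half-planes fill a pseudoconvex manifold, and solve the $\db$-equation on it with all derivatives rapidly decreasing up to the real boundary. We also derive normal forms for sprays of scalar curvature and for smooth Finsler metrics of constant flag curvature.
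\end{abstract}

\section{Introduction and main results}

A \emph{Finsler metric} on an $n$-manifold $M$ is a function $F(x,y)$ that is smooth and positive on $TM\setminus\{0\}$, positively $1$-homogeneous in $y$, and \emph{strongly convex}, meaning that $(F^2)_{y^iy^j}$ is positive definite. It has \emph{scalar flag curvature} if its flag curvature is a function $K(x,y)$ of the flagpole alone. This class contains the metrics of constant flag curvature and the projectively flat metrics of Hilbert's fourth problem. Its description for $n\ge3$ is a basic problem of Finsler geometry.

The problem has been solved for Randers metrics. Bao, Robles, and Shen \cite{BRS} treated constant flag curvature, and Cheng and Shen \cite{ChengShen} treated scalar flag curvature with isotropic $S$-curvature. Recently Feng \cite{Feng} found a local normal form for all Randers metrics of scalar flag curvature, in terms of finitely many constants and an exact $1$-form. For projectively flat metrics there are the integral formulas of Busemann and Pogorelov \cite{Pogorelov} in the reversible case (see \cite{AlvarezPaiva} on asymmetry), and Shen's representation \cite{ShenAnalytic} in the analytic case. Projectively flat metrics of constant flag curvature are described in \cite{Bryant,ShenFlat,Li}. Beyond these classes, Bryant \cite{Bryant} determined the local generality of analytic structures of constant flag curvature, and Crampin \cite{Crampin} showed that sprays of scalar curvature are locally projectively $R$-flat. Casey, Dunajski, and Tod \cite{CDT} related the case $n=3$ to anti-self-dual conformal structures.

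Here we remove the Randers hypothesis and give a normal form for the whole class. Free functions take the place of the constants in \cite{Feng}. To state the result, let
\[
\Hil g(t)=\frac1\pi\,\mathrm{p.v.}\!\int_\R\frac{g(\sigma)}{\sigma-t}\,d\sigma
\]
be the Hilbert transform, and let $\BB_r\subset\R^n$ be the open ball of radius $r$ about $0$. A \emph{Schwartz pair} is a pair $\varphi=(\varphi_+,\varphi_-)$ of Schwartz maps on $\R^n$ that agree on $\BB_1$. For a curve $\gamma\colon\R\to\R^n$ we write
\[
\varphi[\gamma](t)=\varphi_{\sgn t}(\gamma(t)).
\]
An $\R^n$-valued Schwartz pair is \emph{small} if $(1+|x|)^4|\partial^I\varphi_\pm|\le\varepsilon_n$ for $|I|\le4$, where $\varepsilon_n>0$ is the dimensional constant of Lemma~\ref{lem:bishop}. For such a pair, and for $A,B\in\R^n$ with $B\ne0$, the equation
\begin{equation}\label{eq:bishop}
\gamma(t)=A+tB+\Hil\bigl(\varphi[\gamma]\bigr)(t)
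\end{equation}
has a unique solution with $\gamma-A-tB\in L^2$, obtained by Picard iteration. Given $x\in\BB_{1/4}$ and $y\ne0$, exactly one of the solutions with $|A|<1/2$ satisfies $\gamma(0)=x$ and $\gamma'(0)=y$. We call it $\gamma_{x,y}$ and write $B(x,y)$ for its asymptotic velocity.

\begin{theorem}\label{thm:main}
Let $F$ be a smooth, strongly convex Finsler metric on a manifold of dimension $n\ge3$. Then $F$ has scalar flag curvature if and only if every point is the origin of a chart with image $U\subset\BB_{1/4}$ in which
\begin{equation}\label{eq:F}
F(x,y)=\frac1\pi\,\mathrm{p.v.}\!\int_\R\frac{\psi[\gamma_{x,y}](t)-\psi(x)}{t^2}\,dt+df_x(y).
\end{equation}
Here $\gamma_{x,y}$ is defined by \eqref{eq:bishop} for a small Schwartz pair $\varphi$, $\psi$ is a real-valued Schwartz pair, and $f\in C^\infty(U)$. Near $t=0$, the curves $\gamma_{x,y}$ are the oriented geodesics of $F$.
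\end{theorem}

The data $\varphi_\pm,\psi_\pm,f$ satisfy no differential equation, and one choice of data represents $F$ in all directions $y\neq0$. The only further constraint is the open condition that \eqref{eq:F} be positive and strongly convex.

The geodesics depend only on $\varphi$, and they have a normal form of their own. Put $G_\varphi(x,y)=-\frac12\gamma_{x,y}''(0)$.

\begin{theorem}\label{thm:spray}
Let $G$ be a smooth spray on $TM\setminus\{0\}$, where $\dim M\ge3$. Then $G$ has scalar curvature if and only if every point is the origin of a chart in which $G$ is projectively related to $G_\varphi$ for a small Schwartz pair $\varphi$. It is $R$-flat if and only if one can always arrange that $G=G_\varphi$.
\end{theorem}

For constant flag curvature the integral in \eqref{eq:F} can be replaced by a simpler expression. On the upper half-plane $\HH$, set
\[
\Cau g(\lambda)=\frac1\pi\int_\R\frac{g(\sigma)}{\sigma-\lambda}\,d\sigma,\qquad w_{x,y}(\lambda)=A+\lambda B+\Cau\bigl(\varphi[\gamma_{x,y}]\bigr)(\lambda)\in\C^n .
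\]
A \emph{crossing parameter} of a family of curves with an immersed hypersurface is a parameter value at which the curve meets the hypersurface transversally. We require this value and the corresponding point of the hypersurface to depend smoothly on the curve.

\begin{corollary}\label{cor:constant}
A smooth, strongly convex Finsler metric in dimension $n\ge3$ has constant flag curvature $K\in\{0,-1,1\}$ if and only if every point is the origin of a chart in which, for a small Schwartz pair $\varphi$, it has the following form.
\begin{enumerate}
\item[\textup{(i)}] For $K=0$: $F=N(B(x,y))$, where $N$ is smooth and positively $1$-homogeneous on $\R^n\setminus\{0\}$.
\item[\textup{(ii)}] For $K=-1$: $F=1/(2\lambda_*)$, where $\lambda_*(x,y)>0$ is a crossing parameter of $\gamma_{x,y}$ with a real hypersurface in $\R^n$.
\item[\textup{(iii)}] For $K=1$: $F=\im\lambda_*/|\lambda_*|^2$, where $\lambda_*(x,y)\in\HH$ is a crossing parameter of $w_{x,y}$ with a complex hypersurface in $\C^n$.
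\end{enumerate}
\end{corollary}

Equation \eqref{eq:bishop} is a form of Bishop's equation \cite{Bishop}. It says that the two halves of the boundary of $w_{x,y}$ lie on the totally real graphs $\{x+i\varphi_\pm(x)\}$. The idea of encoding a smooth geometry by such discs, and of collapsing the boundary of a disc bundle, is due to LeBrun and Mason \cite{LM1,LM2}; see also \cite{Lam}. Their results concern compact manifolds, where the rigidity of projective space identifies the complex manifold. A germ of a Finsler metric offers no such compactness. We use instead a pseudoconvex domain that is slit along the real points outside a ball. The two sides of the slit give $\varphi_+$ and $\varphi_-$, and the main analytic step is a $\db$-theorem with estimates up to the slit and at infinity.

\vskip 3mm

Section~\ref{sec:prelim} collects the standard facts that we use. Section~\ref{sec:suff} solves \eqref{eq:bishop} and proves sufficiency in both theorems. Section~\ref{sec:complex} attaches a complex manifold to a spray of scalar curvature, and Section~\ref{sec:dbar} solves the $\db$-equation on it (Proposition~\ref{prop:dbar}). Necessity follows in Section~\ref{sec:normal}. Section~\ref{sec:examples} contains the proof of Corollary~\ref{cor:constant} and examples.

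\section{Preliminaries}\label{sec:prelim}

We follow \cite{ShenBook} for sprays. A spray $\mathcal S=y^k\partial_{x^k}-2G^k\partial_{y^k}$ has geodesics $\gamma''+2G(\gamma,\gamma')=0$. Its Jacobi fields satisfy $\mathcal D^2J+RJ=0$, where $\mathcal DJ=J'+G_yJ$ and $R$ is the Jacobi endomorphism. One has $\mathcal D\gamma'=0$ and $R\gamma'=0$. The spray has \emph{scalar curvature} if $R\equiv\mathsf r\Id$ modulo $\R y$ for a function $\mathsf r(x,y)$, and it is \emph{$R$-flat} if $R=0$. A Finsler metric has scalar flag curvature exactly when its spray $G_F$ has scalar curvature, and then $\mathsf r=KF^2$.

\begin{lemma}[{\cite{ShenBook}}]\label{lem:proj}
Sprays with the same oriented geodesics are related by $\tilde G=G+\mathsf Py$, and
\[
\tilde R^i{}_k=R^i{}_k+\Xi\,\delta^i_k+\bigl(3\mathsf P_{|k}-3\mathsf P\mathsf P_{y^k}+\Xi_{y^k}\bigr)y^i,\qquad \Xi=\mathsf P^2-\mathcal S\mathsf P,
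\]
where the bar denotes the horizontal derivative for $G$. If $\tilde G=G_F$, then $\mathsf P=\mathcal SF/(2F)$.
\end{lemma}

Thus scalar curvature is a projective invariant. If $K=-1$, then $G_F-Fy$ is $R$-flat, because $F$ is horizontally constant for $G_F$. If $G_F$ is projectively related to an $R$-flat spray $G$, then along the geodesics of $G$,
\begin{equation}\label{eq:K}
K=u^3u'',\qquad u=F(\gamma,\gamma')^{-1/2}.
\end{equation}

The Hilbert transform is an isometry of every Sobolev space $H^k(\R)$, and $\Cau g$ has boundary values $\Hil g+ig$. If $h$ is holomorphic on $\HH$, continuous up to $\R$ and $O(1/|\lambda|)$, then $\re h=\Hil(\im h)$ on $\R$. For Schwartz functions $g$,
\begin{equation}\label{eq:commute}
\Hil(tg)=t\,\Hil g+\frac1\pi\int g,\qquad \Cau(tg)=\lambda\,\Cau g+\frac1\pi\int g .
\end{equation}

We regard $\overline\HH=\HH\cup\RP^1$ as a closed disc in the Riemann sphere. By Borel's lemma, a smooth function on $\RP^1$, possibly with parameters, has an \emph{almost holomorphic} extension to $\overline\HH$: a smooth extension whose $\db$ vanishes to infinite order on $\RP^1$. An almost holomorphic function that vanishes on $\RP^1$ vanishes there to infinite order.

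\begin{lemma}[{H\"ormander's estimate; \cite[Chapter VIII, \S6]{Demailly}}]\label{lem:hormander}
Let $(\Omega,\omega)$ be a K\"ahler manifold with a smooth plurisubharmonic exhaustion. Suppose that $i\partial\db\phi+\Ric(\omega)\ge c\,\omega$, where $\phi$ is smooth and $c$ is a positive continuous function. Then every $\db$-closed $(0,1)$-form $\alpha$ with $\int c^{-1}|\alpha|^2e^{-\phi}<\infty$ equals $\db v$ for some $v$ with $\int|v|^2e^{-\phi}\le\int c^{-1}|\alpha|^2e^{-\phi}$.
\end{lemma}

\section{Geodesics and curvature of the normal form}\label{sec:suff}

\begin{lemma}\label{lem:bishop}
There is $\varepsilon_n>0$ such that the following holds for every small Schwartz pair $\varphi$. Equation \eqref{eq:bishop} has a unique solution $\gamma=A+tB+h$ with $h\in L^2$. For $|A|<1/2$, the function $h$ depends smoothly on $(A,B)$ as an element of every $H^k$. The map $(A,B)\mapsto(\gamma(0),\gamma'(0))$ is a diffeomorphism of $\BB_{1/2}\times(\R^n\setminus\{0\})$ onto an open set containing $\BB_{1/4}\times(\R^n\setminus\{0\})$. Finally, $G_\varphi$ is a spray whose geodesics are the curves $\gamma_{x,y}$ near $t=0$.
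\end{lemma}

\begin{proof}
For small $\varepsilon_n$ we have $|d\varphi_\pm|\le1/2$, so $h\mapsto\Hil(\varphi[A+tB+h])$ is a contraction of $L^2$. By uniqueness, replacing $B$ by $cB$ with $c>0$ replaces $\gamma(t)$ by $\gamma(ct)$. We may therefore assume $1/2\le|B|\le2$.

Let $|A|\le1/2$ and $\sup|h|<1/8$. Then $A+tB+h$ lies in $\BB_1$ for $|t|\le1/8$, so the switch from $\varphi_-$ to $\varphi_+$ can be made with a fixed smooth cutoff in $t$. Hence $\varphi[A+tB+h]\in H^k$ depends smoothly on $(A,B,h)$ for $h\in H^k$, $k\ge2$. On a small fixed ball in $H^2$, this map and its first derivatives are $O(\varepsilon_n)$. The contraction principle shows that $h$ and its first derivatives in $(A,B)$ are $O(\varepsilon_n)$ in $H^2$. The map $(A,B)\mapsto(A+h(0),B+h'(0))$ is therefore $C^1$-close to the identity. As it commutes with scaling of the second factor, it is injective and has the stated image.

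If $M\in H^k$ with $k\ge2$ and $\sup|M|\le1/2$, then $u\mapsto u-\Hil(Mu)$ is invertible on $H^k$. Indeed, it is invertible on $L^2$, and difference quotients raise the regularity of a solution one derivative at a time. For $M=(d\varphi)[\gamma]$ we have $h'-\Hil(Mh')=\Hil(MB)$, so $h\in H^k$ implies $h\in H^{k+1}$. The implicit function theorem in $H^k$ gives smooth dependence.

For small $t_0$ the arc of $\gamma$ between $0$ and $t_0$ lies in $\BB_1$. Hence $\gamma(\cdot+t_0)$ is the solution with parameters $(A+t_0B,B)$. This proves the last assertion.
\end{proof}

\begin{lemma}\label{lem:jacobi}
Let $P=\partial\gamma/\partial A$ and $\widehat P=\partial w/\partial A$. These matrices are invertible. The variations $(\delta A,\delta B)$ correspond linearly and bijectively to pairs $(\alpha,\beta)\in\R^n\times\R^n$ in such a way that
\begin{equation}\label{eq:jacobi}
\delta B=\beta,\qquad \delta\gamma(t)=P(t)(\alpha+t\beta),\qquad \delta w(\lambda)=\widehat P(\lambda)(\alpha+\lambda\beta).
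\end{equation}
In particular, $G_\varphi$ is $R$-flat.
\end{lemma}

\begin{proof}
The function $M=(d\varphi)[\gamma]$ is Schwartz in $t$, and $P=\Id+\Hil(MP)$, $\widehat P=\Id+\Cau(MP)$. Both are uniformly close to $\Id$, the second by the maximum principle. By \eqref{eq:commute}, the field $J=P(\alpha+t\beta)$ satisfies
\[
J=\Bigl(\alpha-\frac1\pi\int MP\beta\Bigr)+t\beta+\Hil(MJ).
\]
This is the linearization of \eqref{eq:bishop}, and its solution is unique by contraction in $L^2$. This gives $\delta\gamma$, and the second identity in \eqref{eq:commute} gives $\delta w$. Since $P\beta$ and $tP\beta$ are both Jacobi fields, $\mathcal D(P\beta)=0$. Hence $RP\beta=0$ for all $\beta$.
\end{proof}

\begin{lemma}\label{lem:EL}
Let $L(x,y)$ be smooth, and let $\tau(A,B,t)$ be smooth with $\partial_t\tau=L(\gamma,\gamma')$ near $t=0$. Write $\delta\tau=k_0(t)\alpha+k_1(t)\beta$. Then $\gamma$ satisfies the Euler--Lagrange equation of $L$ near $t=0$ if and only if $k_1-tk_0$ is affine in $t$ there.
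\end{lemma}

\begin{proof}
With $J=\delta\gamma$ we have $\partial_t\delta\tau=L_xJ+L_yJ'$. If $L_x=(L_y)'$, then $k_0-L_yP$ and $k_1-tL_yP$ are constant, so $k_1-tk_0$ is affine.

Conversely, let $k_1-tk_0=c_1-tc_0$ and put $p=(k_0-c_0)P^{-1}$. Then $\delta\tau=pJ+c_0\alpha+c_1\beta$, so $L_xJ+L_yJ'=p'J+pJ'$. At a given time $J$ and $J'$ are arbitrary. Hence $L_y=p$ and $L_x=p'$.
\end{proof}

\begin{proof}[Proof of sufficiency in Theorems~\ref{thm:main} and~\ref{thm:spray}]
For Theorem~\ref{thm:spray}, combine Lemmas~\ref{lem:proj} and~\ref{lem:jacobi}. Now let $F$ be given by \eqref{eq:F}, and set
\begin{equation}\label{eq:tau}
\tau=\Hil\bigl(\psi[\gamma]\bigr)+f(\gamma).
\end{equation}
Integration by parts gives $(\Hil g)'(0)=\frac1\pi\,\mathrm{p.v.}\!\int(g(t)-g(0))t^{-2}dt$. Together with translation invariance, this shows that \eqref{eq:F} is equivalent to $\partial_t\tau=F(\gamma,\gamma')$ near $t=0$.

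With $g=(d\psi)[\gamma]P$, we have $k_0=\Hil g+df\,P$ and $k_1=\Hil(tg)+t\,df\,P$. By \eqref{eq:commute}, $k_1-tk_0$ is constant. Lemma~\ref{lem:EL} shows that the curves $\gamma_{x,y}$ are extremals of $F$. Since $F$ is strongly convex, $G_F$ is projectively related to the $R$-flat spray $G_\varphi$. Hence $F$ has scalar flag curvature.
\end{proof}

\section{Complexification of a spray of scalar curvature}\label{sec:complex}

Let $G$ be a spray of scalar curvature near $0\in\R^n$, $n\ge3$. Dilating the coordinates turns it into $G_s(x,y)=sG(sx,y)$. This family is smooth in $s$, and $G_0=0$. The objects that we construct from $G_s$ depend smoothly on $s\in[0,s_0]$. We decrease $s_0$ finitely many times, and constants are independent of $s$. In statements involving a Finsler metric $F$, the value $s>0$ is fixed and $F$ is written in the dilated coordinates.

A dot denotes the standard bilinear product on $\R^n$ or $\C^n$. Put
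\[
Q_r=\{q=(a,b)\in\R^n\times S^{n-1}: a\cdot b=0,\ |a|<r\},\qquad Q=\overline{Q_1}.
\]
Along the geodesic of $G_s$ with initial data $q$, let $u_0,u_1$ solve $u''+\mathsf ru=0$ with
\[
u_0(0)=1,\quad u_0'(0)=-m(q),\qquad u_1(0)=0,\quad u_1'(0)=1.
\]
Here $m=O(s)$ is a smooth function that will be chosen in Lemma~\ref{lem:real}. We reparametrize the geodesic by $t=u_1/u_0$ and denote it by $\gamma(q,t)$, $|t|\le10$. For $s=0$ it is $a+tb$.

Modulo $\gamma'$, each Jacobi field has the form $u_0(e_0+te_1)$ with $e_0,e_1$ parallel. Their initial values lie in $\R^n/\R b\cong b^\perp$. This defines a map $T_qQ\to b^\perp\oplus b^\perp$, which is an isomorphism for $s=0$ and hence for small $s$. For $c\in b^\perp$, let $H_c$ and $V_c$ be the preimages of $(c,0)$ and $(0,c)$. Since $e_0(0)\equiv\delta a$ modulo $b$,
\begin{equation}\label{eq:rho}
V_c|a|^2=0,\qquad H_c|a|^2=2a\cdot c.
\end{equation}
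The kernel of $d\gamma$ consists of the vectors
\begin{equation}\label{eq:Lax}
L_c=V_c-tH_c+p_c(q,t)\,\partial_t ,
\end{equation}
where $p_c$ is smooth and linear in $c$. The next lemma is a form of Grossman's description \cite{Grossman} of torsion-free path geometries.

\begin{lemma}\label{lem:Lax}
The function $p_c$ is a polynomial of degree at most $3$ in $t$. If $G$ is $R$-flat and $m=0$, its degree is at most $2$. The fields \eqref{eq:Lax} remain in involution when $t$ is replaced by a complex variable $\lambda$ and $\partial_t$ by $\partial_\lambda$.
\end{lemma}

\begin{proof}
Choose a local frame $c_1,\dots,c_{n-1}$ of $b^\perp$ and write $L_j=L_{c_j}$, and so on. The $TQ$-component of $[L_j,L_k]$ is
\[
[V_j-tH_j,V_k-tH_k]-p_jH_k+p_kH_j .
\]
Since $\ker d\gamma$ is involutive, this vector is annihilated by the linear map $V_c\mapsto tc$, $H_c\mapsto c$. Hence $p_jc_k-p_kc_j$ is a polynomial of degree at most $3$. As $n-1\ge2$, so is each $p_j$. In the identity $[L_j,L_k]=\sum_l f_{jk}^lL_l$, the coefficients are the $V$-components of the bracket and so are polynomials. The identity therefore holds for complex $t$.

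If $G$ is $R$-flat and $m=0$, then $t$ is the affine parameter. Jacobi fields are then exactly of the form $e_0+te_1$ with parallel vector fields $e_0,e_1$. A parallel field that is tangent to $\gamma$ is a constant multiple of $\gamma'$. Thus $d\gamma(V_c-tH_c)$ is $\gamma'$ times a polynomial of degree at most $2$.
\end{proof}

We next continue the geodesics to all real $t$.

\begin{lemma}\label{lem:real}
One can choose $m$, with $m=0$ if $G$ is $R$-flat, so that the following holds.
\begin{enumerate}
\item[\textup{(i)}] There are smooth maps $X_\infty\colon Q\to\R^n$ and $X_1\colon Q\times\RP^1\to\R^n$ such that $X=tX_\infty+X_1$ satisfies $L_cX=0$, and $X=\gamma$ for $|t|\le2$. For $s=0$ we have $X=a+tb$.
\item[\textup{(ii)}] Let $F$ be a Finsler metric with the oriented geodesics of $G$. Then there are a real $1$-form $\vartheta$ on $Q$ and a smooth real function $\tau$ on $Q\times\RP^1$ such that
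\[
L_c\tau+\vartheta(L_c)=0,\qquad \partial_t\tau=F(\gamma,\gamma')\quad\text{for }|t|\le2.
\]
Moreover, $d\vartheta(L_c,L_{c'})=0$ for all complex values of $t$.
\end{enumerate}
\end{lemma}

\begin{proof}
Start with $m=0$. In the coordinate $\mu=1/t$,
\[
t^{-1}L_c=\mu V_c-H_c-\mu^3p_c(q,1/\mu)\,\partial_\mu .
\]
By Lemma~\ref{lem:Lax}, the $L_c$ therefore define a smooth foliation of $Q\times\RP^1$.

The field $W=t^{-1}L_a$ is tangent to the leaves. On $|t|\ge1$ it is $O(|a|)$, and $W|a|^2=-2|a|^2$ by \eqref{eq:rho}. For $s=0$ it preserves $a+tb$, and hence $t^2+|a|^2$. In general it differs from that field by $O(s|a|)$. So every forward trajectory starting in $|t|\ge2$ stays in $|t|>1$ and converges to a point $(0,b',t')$. Trajectories starting in $2\le|t|\le4$ stay in $|t|<5$.

For $|t|\ge1$ the submanifold $\{a=0\}$ is transverse to the leaves and of complementary dimension. The limit is thus obtained by flowing for a fixed long time and then projecting along plaques. Hence $(b',t')$ is smooth in $(s,q,t)$ and constant along the leaves in $|t|\ge2$.

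(i) Let $\chi$ be a cutoff supported in $(-6,6)$ and equal to $1$ on $[-5,5]$. For $|t|\ge2$ define
\[
X(q,t)=\chi(t')\,\gamma(0,b',t')+(1-\chi(t'))\,t'b' .
\]
This is constant along leaves and agrees with $\gamma$ for $2\le|t|\le4$, so we extend it by $\gamma$. For $s=0$ we have $X=a+tb$ and $1/t'=\mu(1+\mu^2|a|^2)^{-1/2}$. For small $s$, the function $1/t'$ therefore has a simple zero along a graph $\mu=m(q)$ with $m=O(s)$, and no other zero.

Replacing $u_0$ by $u_0-mu_1$ replaces $\mu$ by $\mu-m$. This M\"obius change identifies the old and new foliations for small $|t|$, and hence everywhere, as both are rational in $t$. In the new parameter $X/t$ is smooth at $t=\infty$, which gives the form of $X$. If $G$ is $R$-flat, then $\deg p_c\le2$, so $\{\mu=0\}$ is a union of leaves and $m=0$.

(ii) We use the original parameter, and make the same change at the end. On $Q\times[-10,10]$, let $\theta=F_{y^i}(\gamma,\gamma')\,d\gamma^i$ and $\tau_0=\int_0^tF(\gamma,\gamma')\,dt$. The Euler--Lagrange equation gives $\iota_{\partial_t}d\theta=0$, so $\vartheta=\theta-d\tau_0$ is a form on $Q$. Since $\theta$ vanishes on the leaves, $d\vartheta(L_c,L_{c'})=0$. This identity is polynomial in $t$, so it holds for all complex $t$.

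For $|t|\ge2$, define $\tau$ as $\chi(t')\tau_0(0,b',t')$ plus the integral of $\vartheta$ along the trajectory from $(q,t)$ to $(0,b',t')$. Because $\vartheta$ is closed on leaves, $\tau$ is smooth and $d\tau=-\vartheta$ on leaves. It agrees with $\tau_0$ for $2\le|t|\le4$, and we extend it by $\tau_0$.
\end{proof}

Write $X_1=a+sX_2$ and extend $X_2$ almost holomorphically to $Q\times\overline\HH$. Define
\[
z(q,\lambda)=\lambda X_\infty(q)+X_1(q,\lambda),\qquad D_r^+=z(Q_r\times\HH),\qquad D_r=D_r^+\cup\BB_r .
\]
For $z=\xi+i\eta\in\C^n$ put $\jz=(1+|z|^2)^{1/2}$ and $d(z)=|\eta|/\jz^2$. When $s=0$, the set $D_r^+$ is
\[
Z_r=\{\xi+i\eta:\ |\xi\wedge\eta|<r|\eta|\}.
\]

\begin{lemma}\label{lem:domain}
The map $z$ is a diffeomorphism of $Q_1\times\HH$ onto $D_1^+\subset\C^n\setminus\R^n$, so $\rho=|a|^2$ is a function on $D_1^+$. There are $C>0$ and $c_0\in(0,1/4)$ such that for $1/4\le r\le9/10$:
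\begin{enumerate}
\item[\textup{(i)}] $Z_{r-Cs}\subset D_r^+\subset Z_{r+Cs}$.
\item[\textup{(ii)}] If $z\in D_r^+$ and $r+\delta\le1$, then $D_{r+\delta}^+$ contains the points $z+u$ with $u$ real and $|u|\le c_0\delta$, the points $z+i\sigma\eta/|\eta|$ with $0\le\sigma\le c_0\delta$, and the ball of radius $c_0\delta\,d(z)$ about $z$.
\item[\textup{(iii)}] $\dist\bigl(r^2-z\cdot z,\,(-\infty,0]\bigr)\ge c_0|\eta|^2$ on $D_r^+$.
\item[\textup{(iv)}] $\limsup\rho(z)\le|\xi_0|^2$ as $z\to\xi_0\in\R^n$, and $D_r$ is open.
\end{enumerate}
\end{lemma}

\begin{proof}
The function $\im\lambda/(1+|\lambda|^2)$ is a defining function for the boundary of $\overline\HH$, and $X_1$ is real on that boundary. Hence $\im X_1=Y\im\lambda/(1+|\lambda|^2)$ with $Y$ smooth and $O(s)$. Therefore $z=\hat a+\lambda\hat b$, where
\[
\hat a=\re X_1-\frac{\re\lambda}{1+|\lambda|^2}\,Y,\qquad \hat b=X_\infty+\frac{Y}{1+|\lambda|^2}
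\]
are real, smooth on $Q\times\overline\HH$, and equal to $a,b$ for $s=0$.

Each point of $\C^n\setminus\R^n$ is uniquely $a_0+\lambda_0b_0$ with $|b_0|=1$, $a_0\perp b_0$ real and $\lambda_0\in\HH$. For our point,
\[
b_0=\hat b/|\hat b|,\qquad a_0=\hat a-(\hat a\cdot b_0)b_0,\qquad \lambda_0=|\hat b|\lambda+\hat a\cdot b_0 .
\]
Thus $(q,\lambda)\mapsto(a_0,b_0,\lambda_0)$ is smooth on the compact manifold $Q\times\overline\HH$. It is $O(s)$-close to the identity in $C^\infty$ and takes $\lambda\in\RP^1$ to $\lambda_0\in\RP^1$. It is therefore an embedding, and (i) follows. We also see that $|\eta|\asymp\im\lambda$ and $d\asymp\im\lambda/(1+|\lambda|^2)$.

The function $a$ has bounded differential in $(a_0,b_0,\lambda_0)$. These coordinates move with bounded speed under real translations and under radial motion of $\eta$. They move with speed $O(1/d)$ under any motion of unit speed. This proves (ii).

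The function $e=z-a-\lambda b$ has vanishing $1$-jet at $\lambda=0$, so $|\nabla_\lambda e|\le Cs\min(1,|\lambda|)$. Hence
\[
z\cdot z=|a|^2+\lambda^2+\tilde e,\qquad |\nabla_\lambda\tilde e|\le Cs|\lambda| .
\]
Since $\tilde e$ vanishes at $0$ and is real on $\R$, we get $|\tilde e|\le Cs|\lambda|^2$ and $|\im\tilde e|\le Cs|\lambda|\im\lambda$. If $|\re\lambda|\le\frac12\im\lambda$, then $\re(r^2-z\cdot z)\ge\frac12(\im\lambda)^2$. Otherwise $|\im(z\cdot z)|\ge\frac12(\im\lambda)^2$. This proves (iii).

For real $\lambda$ the same formula gives $|X|\ge|a|$, which yields the first part of (iv). By this and (i), all nonreal points near a point of $\BB_r$ lie in $D_r^+$. So $D_r$ is open.
\end{proof}

\begin{lemma}\label{lem:Gamma}
The fields $\partial_{\bar\lambda}$ and $L_c$ span the $(0,1)$-bundle of a complex structure on $D^+_{9/10}$. It extends smoothly to $D_{9/10}$, where its Cauchy--Riemann operator is
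\[
\db_\Gamma v=\db v-\Gamma\partial v=\Bigl(\frac{\partial v}{\partial\bar z_k}-\sum_j\Gamma_k^j\frac{\partial v}{\partial z_j}\Bigr)_k ,
\]
with
\begin{equation}\label{eq:flat}
|\partial^I\Gamma|\le C_{I,N}\,s\,d^N\qquad\text{for all }I,N.
\end{equation}
In the situation of Lemma~\ref{lem:real}(ii), extend $\tau$ almost holomorphically. Then $\alpha^0=(d\tau+\vartheta)^{0,1}$ is $\db_\Gamma$-closed, and all its derivatives are $O(d^N)$ for every $N$.
\end{lemma}

\begin{proof}
The distribution is involutive by Lemma~\ref{lem:Lax}, since $\partial_{\bar\lambda}$ commutes with $L_c$. It is transverse to its conjugate because $\im\lambda>0$.

The function $(\lambda+i)^{-3}L_cz$ is smooth on $Q\times\overline\HH$, almost holomorphic, and zero on $Q\times\RP^1$. So it vanishes there to infinite order. It also vanishes for $s=0$. Writing $L_0=\partial_{\bar\lambda}$, we conclude that $L_kz$ and all its derivatives are $O(sd^N)$ for $0\le k\le n-1$.

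By the proof of Lemma~\ref{lem:domain}, the matrix of the frame $(L_k,\bar L_k)$ in the basis $(\partial_{\bar z_j},\partial_{z_j})$, its inverse, and each of their derivatives are bounded by powers of $1/d$. Its determinant has modulus $|\det(L_k\bar z_j)|^2+O(sd^N)$. Hence the inverse of $(L_k\bar z_j)$ obeys bounds of the same type. Multiplying $(L_kz_j)$ by this inverse gives $-\Gamma$ and \eqref{eq:flat}. Extended by zero to the real points, $\Gamma$ is smooth, and the structure is integrable there by continuity. The Newlander--Nirenberg theorem makes $D_{9/10}$ a complex manifold.

The same argument applies to $\partial_{\bar\lambda}\tau$ and $L_c\tau+\vartheta(L_c)$, and gives the estimate for $\alpha^0$. This form is closed because $d\vartheta$ vanishes on pairs of $(0,1)$-vectors.
\end{proof}

\section{Rapidly decreasing solutions of the $\db$-equation}\label{sec:dbar}

\begin{lemma}\label{lem:L2}
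Let $1/2\le r\le3/4$, and let $\alpha$ be a smooth $\db_\Gamma$-closed $(0,1)$-form on $D_r$ with $\jz\alpha\in L^2$. Then $\alpha=\db_\Gamma v$ for a smooth function $v$ with
\[
\|\jz^{-1}v\|_{L^2(D_r)}\le C\,\|\jz\alpha\|_{L^2(D_r)},
\]
where $C$ is independent of $r$ and $s$.
\end{lemma}

\begin{proof}
Levi forms refer to the complex structure of Lemma~\ref{lem:Gamma} unless stated otherwise.

\emph{Step 1: The level sets of $\rho$ are pseudoconvex where $|a|\ge1/4$.}
A level set is $\Sigma\times\HH$ with $\Sigma\subset Q$. By \eqref{eq:rho}, its $(0,1)$-tangent space is spanned by $\partial_{\bar\lambda}$ and the $L_c$ with $c\perp a,b$. Let $\theta$ be a local real $1$-form on $\Sigma$ whose kernel is spanned by the corresponding $V_c,H_c$. Its pullback defines the complex tangent space. So the Levi form is a nowhere vanishing real multiple of $(\zeta,\zeta')\mapsto i\,d\theta(\zeta,\bar\zeta')$, and $\partial_{\bar\lambda}$ lies in its kernel.

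Involutivity gives $d\theta(L_c,L_{c'})=0$ for all $\lambda$. Hence $d\theta(V_c,V_{c'})=d\theta(H_c,H_{c'})=0$, and $d\theta(V_c,H_{c'})$ is symmetric in $c,c'$. It follows that
\[
i\,d\theta(L_c,\bar L_{c'})=-2\im\lambda\;d\theta(V_c,H_{c'}).
\]
The signature of the Levi form is therefore independent of $\lambda$, and we may take $\lambda=i$. For $s=0$ we have $\rho=|\xi|^2-(\xi\cdot\eta)^2/|\eta|^2$. For a unit vector $c\perp a,b$ and $\zeta\in\C$, this gives
\[
\rho(a+ib+\zeta c)=|a|^2+(\re\zeta)^2+O(|\zeta|^4).
\]
So the Levi form is positive definite on the span of these $L_c$. By compactness this persists for small $s$.

\emph{Step 2: A barrier at the real boundary.}
By Lemma~\ref{lem:domain}(iii), the function
\[
E=|z|^2-\log\re\sqrt{r^2-z\cdot z}
\]
is smooth on $D_r$, and its first two derivatives are bounded by a fixed power of $1/d$. For the standard complex structure, the second term is minus the logarithm of a positive pluriharmonic function. So the standard Levi form of $E$ is at least that of $|z|^2$. By \eqref{eq:flat}, passing to our structure changes it by $O(s)$. Thus $E$ is plurisubharmonic on $D_r$.

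The set $\Omega_l=\{z\in D_r:E<l\}$ is bounded. The real points of its closure lie in a compact subset of $\BB_r$, since $\re\sqrt{r^2-z\cdot z}\ge e^{-l}$ on $\Omega_l$. So every boundary point either lies in $D_r$ and has $E=l$, or is nonreal and has $\rho=r^2$.

\emph{Step 3: Exhaustion.}
By Lemma~\ref{lem:domain}(iv), for $r'<r$ close to $r$ the set $\Omega_l\cap\{\rho\ge r'^2\}$ is relatively compact in $D_{9/10}^+$. On this set, Step 1 bounds the Levi form of $\rho$ at a vector $\zeta$ below by $-C_l|\zeta||\partial\rho(\zeta)|$. Completing the square bounds the Levi form of $u=-\log(r^2-\rho)$ below by $-C_l^2|\zeta|^2/4$.

Choose a smooth convex function $\chi$ with $0\le\chi'\le1$, tending to $\infty$ at $\infty$, such that $\chi(u)=0$ where $\rho\le r'^2$. Extend $\chi(u)$ by zero to the real points of $\Omega_l$. For large $C'$,
\[
\chi(u)-\log(l-E)+C'|z|^2
\]
is a smooth plurisubharmonic exhaustion of $\Omega_l$.

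Let $\omega$ be the K\"ahler form with potential $|z|^2$. By \eqref{eq:flat}, it is uniformly equivalent to the Euclidean metric, and its Ricci form is $O(s\jz^{-4})$. For $\phi=\log\jz^2$, the hypothesis of Lemma~\ref{lem:hormander} holds with $c$ a constant multiple of $\jz^{-4}$. We obtain the estimate on each $\Omega_l$ with a uniform constant. A weak limit as $l\to\infty$ solves the equation on $D_r$, and it is smooth by ellipticity.
\end{proof}

The solution just found need not have boundary values or decay. We correct it by an iteration that alternates solving with smoothing, in the spirit of Nash's method and of Dufresnoy's passage from $L^2$ estimates to smooth solutions \cite{Dufresnoy}. For smooth functions or forms on $D_r$, put
\[
\|u\|_{k,r}=\sum_{|I|\le k}\|\jz^k\partial^Iu\|_{L^2(D_r)} .
\]

\begin{proposition}\label{prop:dbar}
Let $\alpha$ be a smooth $\db_\Gamma$-closed $(0,1)$-form on $D_{3/4}$ with all norms $\|\alpha\|_{k,3/4}$ finite. Then $\db_\Gamma v=\alpha$ has a smooth solution on $D_{1/2}$ such that, for every $k$,
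\[
\sup_{D_{1/2}}\jz^k|\partial^Iv|\le C_k\|\alpha\|_{k',3/4}\qquad(|I|\le k).
\]
Here $k'$ depends only on $k$ and $n$, and $C_k$ is independent of $s$ and $\alpha$.
\end{proposition}

\begin{proof}
\emph{Step 1: Interior estimates.}
Let $5/8\le r-2\delta<r\le3/4$. Let $\alpha$ be a closed form on $D_r$ with all norms finite, and let $v$ be given by Lemma~\ref{lem:L2}. By Lemma~\ref{lem:domain}(ii), the ball of radius $c_0\delta d(z)$ about $z\in D^+_{r-\delta}$ lies in $D_r$. Apply the rescaled interior elliptic estimate for $\db_\Gamma$ on these balls, and sum over a cover of bounded multiplicity. Since $d\le\jz^{-1}$, for $k\ge1$ we get
\begin{equation}\label{eq:interior}
\sum_{|I|\le k+1}\|d^{\,k+2}\partial^Iv\|_{L^2(D_{r-\delta})}\le C_k\delta^{-k-1}\|\alpha\|_{k,r}.
\end{equation}
The standard derivative $\db v$ equals $\alpha+\Gamma\partial v$, so \eqref{eq:flat} gives
\begin{equation}\label{eq:dbv}
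\|\db v\|_{k,r-\delta}\le C_k\delta^{-k-1}\|\alpha\|_{k,r}.
\end{equation}

\emph{Step 2: A smoothing operator commuting with $\db$.}
Choose a Schwartz function $\kappa$ on $\R^n$ with integral $1$ and all higher moments zero. Choose $\chi\in C_c^\infty(\BB_1)$ equal to $1$ near $0$. For $\sqrt\varepsilon\le c_0\delta$, put $\kappa_\varepsilon(\xi)=\varepsilon^{-n}\kappa(\xi/\varepsilon)\chi(\xi/\sqrt\varepsilon)$. Its moments agree with those of the Dirac mass up to $O(\varepsilon^N)$ for every $N$, and $\int|\xi|^N|\kappa_\varepsilon|\le C_N\varepsilon^N$.

The function
\[
g(\zeta)=\bigl(1+\exp(\zeta^{1/4}-\zeta^{-1/4})\bigr)^{-1}
\]
is holomorphic on the sector $|\arg\zeta|<3\pi/2$. Indeed, the exponent is purely imaginary only for $|\zeta|=1$, and its modulus is then at most $2<\pi$. On $|\arg\zeta|\le\pi$, the function $g-1$ vanishes to infinite order at $0$, and $g$ decreases rapidly at infinity, in both cases with all derivatives.

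On $D_{3/4}$, the function $4-z\cdot z$ avoids $(-\infty,0]$ by Lemma~\ref{lem:domain}(iii). Also $1+|z\cdot z|\asymp\jz^2$ there, by Lemma~\ref{lem:domain}(i) and $|z\cdot z|^2=|z|^4-4|\xi\wedge\eta|^2$. Hence $g_\varepsilon(z)=g(\varepsilon^2(4-z\cdot z))$ is holomorphic for the standard structure, and
\begin{equation}\label{eq:g}
|\partial^Ig_\varepsilon|\le C_{I,N}\langle\varepsilon z\rangle^{-N},\qquad |\partial^I(1-g_\varepsilon)|\le C_{I,N}(\varepsilon\jz)^N .
\end{equation}

Define $Su=g_\varepsilon\cdot(\kappa_\varepsilon*u)$, with convolution in the real variable $\xi$ only. By Lemma~\ref{lem:domain}(ii), $S$ takes functions on $D_{r-\delta}$ to functions on $D_{r-2\delta}$. It commutes with the standard $\db$. A weight $\varpi=\jz^jd^{\,l}$ changes by a bounded factor under real translations of length at most $1$. So Taylor's formula and \eqref{eq:g} give, for all $k,N\ge0$,
\begin{equation}\label{eq:S}
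\sum_{|I|\le k}\|\varpi\,\partial^I(1-S)u\|_{L^2(D_{r-2\delta})}\le C\varepsilon^N\sum_{|I|\le k+N}\|\varpi\jz^N\partial^Iu\|_{L^2(D_{r-\delta})}.
\end{equation}

\emph{Step 3: One correction.}
The form $\alpha'=\alpha-\db_\Gamma Sv$ is closed. Since $S$ commutes with $\db$,
\[
\alpha'=\db_\Gamma(1-S)v=(1-S)\db v-\Gamma\partial(1-S)v .
\]
Estimate the first term by \eqref{eq:S} and \eqref{eq:dbv}. For the second, \eqref{eq:flat} supplies an arbitrarily high power of $d$ as the weight in \eqref{eq:S}, and then \eqref{eq:interior} applies. For $k\ge1$ and $N\ge0$ we obtain
\begin{equation}\label{eq:error}
\|\alpha'\|_{k,r-2\delta}\le C_{k,N}\,\delta^{-k-N-1}\varepsilon^N\|\alpha\|_{k+N,r}.
\end{equation}
No derivative is lost when $N=0$.

Next, $\partial_{\eta_j}=i\partial_{\xi_j}-2i\partial_{\bar z_j}$. Each derivative of $\kappa_\varepsilon*v$ of order at most $k$ is thus a combination of a pure $\xi$-derivative and derivatives of $\kappa_\varepsilon*\db v$. The pure $\xi$-derivative can be put on the kernel at a cost of $\varepsilon^{-k}$. By \eqref{eq:g}, $\jz^{k+1}|\partial^Ig_\varepsilon|\le C\varepsilon^{-k-1}$. Lemma~\ref{lem:L2} and \eqref{eq:dbv} now give
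\begin{equation}\label{eq:Sv}
\|Sv\|_{k,r-2\delta}\le C_k\,\delta^{-k-1}\varepsilon^{-2k-1}\|\alpha\|_{k,r}.
\end{equation}

\emph{Step 4: Iteration.}
Set $r_0=3/4$, $\delta_j=2^{-j-5}$ and $r_{j+1}=r_j-2\delta_j$, so that $r_j\downarrow5/8$. Set $\epsilon_j=\epsilon_0^{2^j}$, where $\epsilon_0<1$ is so small that $\sqrt{\epsilon_j}\le c_0\delta_j$ for all $j$. Starting from $\alpha_0=\alpha$, apply Step 3 with parameters $(r_j,\delta_j,\epsilon_j)$ to obtain $\alpha_{j+1}=\alpha_j-\db_\Gamma S_jv_j$.

The case $N=0$ of \eqref{eq:error} gives $\|\alpha_j\|_{k,r_j}\le C_k^{j^2+1}\|\alpha\|_{k,r_0}$ for every $k\ge1$. Insert this into \eqref{eq:error} with $N=4k+3$, and use \eqref{eq:Sv} and $\epsilon_{j+1}=\epsilon_j^2$. The result is
\[
\|\alpha_{j+1}\|_{k,5/8}+\|S_{j+1}v_{j+1}\|_{k,5/8}\le C_k^{j^2+1}\,\epsilon_j\,\|\alpha\|_{5k+3,3/4}.
\]
The right side is summable in $j$. Hence $v=\sum_jS_jv_j$ solves $\db_\Gamma v=\alpha$ on $D_{5/8}$, and $\|v\|_{k,5/8}\le C_k\|\alpha\|_{5k+3,3/4}$ for all $k\geq 1$.

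\emph{Step 5: Pointwise bounds.}
On $D^+_{9/16}$, Sobolev's inequality on balls of radius $c_0d/16$ bounds $|\partial^Iv|$ by $C|\eta|^{-n}\jz^{-k}$ times one of the norms $\|v\|_{l,5/8}$. The exponent $n$ does not depend on $I$ or $k$. For $z\in D^+_{1/2}$, expand $\sigma\mapsto\partial^Iv(z+i\sigma\eta/|\eta|)$ to order $n$ about $\sigma=c_0/16$ and evaluate at $\sigma=0$. The integral remainder contains the bounded factor $\sigma^n(|\eta|+\sigma)^{-n}$. This removes $|\eta|^{-n}$ from the estimate, which then extends to $\BB_{1/2}$ by continuity.
\end{proof}

\section{Local normal form classification}\label{sec:normal}

The classifying data are the boundary values of the solutions in Proposition~\ref{prop:dbar}.

\begin{lemma}\label{lem:boundary}
Let $v$ be smooth on $D_{1/2}$, with all derivatives rapidly decreasing. Then there are Schwartz functions $v_\pm$ on $\R^n$ that agree on $\BB_{2/5}$, obey the same derivative bounds as $v$, and satisfy
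\[
\lim_{\lambda\to t}v(z(q,\lambda))=v_{\sgn t}(X(q,t))\qquad(q\in Q_{1/4},\ t\in\R).
\]
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:domain}(i), $D^+_{1/4}\subset Z_{2/5}\subset D^+_{1/2}$. For $|\xi|<2/5$, the cone $\{\eta:\xi+i\eta\in Z_{2/5}\}$ is $\R^n\setminus\{0\}$. For $|\xi|\ge2/5$ it has two convex components, distinguished by the sign of $\xi\cdot\eta$. Since $dv$ is bounded, $v(\xi+i\eta)$ has a limit $v_\pm(\xi)$ as $\eta\to0$ in the component of sign $\pm$, with error $O(|\eta|)$. For $|\xi|<2/5$ there is a single limit, which we take for both signs. Locally the limit can be computed along a fixed direction $\eta$, and all $\xi$-derivatives then converge uniformly. This gives smoothness and the bounds.

As $\lambda\to t$, the direction of $\im z(q,\lambda)$ tends to $b+O(s)$. Its product with $X(q,t)$ is $t+O(s(1+|t|))$. If $|X(q,t)|\ge2/5$, then $|t|\ge1/4$, so this product has the sign of $t$.
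\end{proof}

\begin{proof}[Proof of necessity in Theorem~\ref{thm:spray}]
The forms $\db_\Gamma z_j=-(\Gamma^j_k)_k$ are closed, and all their norms are $O(s)$ by \eqref{eq:flat}. Proposition~\ref{prop:dbar} gives a map $v\colon D_{1/2}\to\C^n$ with $\db_\Gamma(z-v)=0$. Its boundary values $v_\pm$ are $O(s)$ in every Schwartz seminorm. For small $s$ the maps
\[
x_\pm(\xi)=4\bigl(\xi-\re v_\pm(\xi)+\re v_+(0)\bigr)
\]
are diffeomorphisms of $\R^n$. They fix $0$, agree on $\BB_{2/5}$, and map this ball onto a set containing $\BB_1$. Hence
\[
\varphi_\pm=-4\,\im v_\pm\circ x_\pm^{-1}
\]
is a Schwartz pair, and it is small if $s$ is small enough. Fix such an $s>0$ and use $x_+$ as the chart.

For $q\in Q_{1/4}$, put $\hat\gamma(t)=x_{\sgn t}(X(q,t))$. For small $|t|$ this is the geodesic $\gamma(q,t)$ in the new chart. Because $\partial_{\bar\lambda}$ has type $(0,1)$, the function
\[
\hat w(\lambda)=4\bigl(z(q,\lambda)-v(z(q,\lambda))+\re v_+(0)\bigr)
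\]
is holomorphic on $\HH$. By Lemma~\ref{lem:boundary}, it has boundary values $\hat\gamma+i\varphi[\hat\gamma]$. Since $X_1$ is smooth on $\overline\HH$ and $v$ decreases rapidly, $\hat w=A+\lambda B+O(1/|\lambda|)$ with the real vectors
\[
A=4X_1(q,\infty)+4\re v_+(0)=4a+O(s),\qquad B=4X_\infty(q).
\]
Applying $\re=\Hil\im$ to $\hat w-A-\lambda B$ shows that $\hat\gamma$ solves \eqref{eq:bishop}.

For small $|a|$ and $|t_0|$ we have $|A+t_0B|<1/2$. Hence $\hat\gamma(t_0+\cdot)=\gamma_{x,y}$ with $(x,y)=(\hat\gamma(t_0),\hat\gamma'(t_0))$. The map $(q,t_0)\mapsto(x,y/|y|)$ takes $\{a=0,\ t_0=0\}$ diffeomorphically onto the sphere of directions at $0$, and it is a local diffeomorphism there. So these pairs cover all directions at all points near $0$. Thus $G$ and $G_\varphi$ have the same oriented geodesics near $0$. If $G$ is $R$-flat, then $m=0$, so $t$ is an affine parameter and $G=G_\varphi$.
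\end{proof}

\begin{proof}[Proof of necessity in Theorem~\ref{thm:main}]
Apply the preceding construction to a spray $G$ with the oriented geodesics of $F$, for instance $G=G_F$. By Lemma~\ref{lem:Gamma} and Proposition~\ref{prop:dbar}, there is a function $v^0$ on $D_{1/2}$, rapidly decreasing with all derivatives, such that $\db_\Gamma v^0=(d\tau+\vartheta)^{0,1}$. Define
\[
\psi_\pm=-\im v^0_\pm\circ x_\pm^{-1},\qquad f=\re v^0_+\circ x_+^{-1}.
\]
Then $\psi$ is a Schwartz pair.

Since $\vartheta(\partial_{\bar\lambda})=0$, the function $T(\lambda)=\tau(q,\lambda)-v^0(z(q,\lambda))$ is holomorphic on $\HH$. It equals the real number $\tau(q,\infty)$ up to $O(1/|\lambda|)$. On $\R$ its imaginary part is $\psi[\hat\gamma]$, and for small $|t|$ its real part is $\tau-f(\hat\gamma)$. Therefore, for small $|t|$,
\[
\tau(q,t)=\tau(q,\infty)+\Hil\bigl(\psi[\hat\gamma]\bigr)(t)+f(\hat\gamma(t)).
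\]
The $t$-derivative of the left side is $F(\hat\gamma,\hat\gamma')$. As observed after \eqref{eq:tau}, this gives \eqref{eq:F} at the points $(\hat\gamma(t_0),\hat\gamma'(t_0))$. Both sides of \eqref{eq:F} are positively homogeneous in $y$, so it holds for all $x$ near $0$ and all $y\ne0$.
\end{proof}

\begin{remark}
(i) The hypothesis $n\ge3$ was used only for the first assertion of Lemma~\ref{lem:Lax}, and it is not needed there for $R$-flat sprays. For $n=2$, formula \eqref{eq:F} therefore describes exactly the metrics that are projectively related to an $R$-flat spray near each point.

(ii) The data $(\varphi,\psi,f)$ are not unique, since $v$ and $v^0$ can be changed by rapidly decreasing holomorphic functions. We do not determine when two sets of data give isometric germs. Nor do we identify the data that give Randers metrics, for which the formula of \cite{Feng} is more explicit.
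\end{remark}

\section{Constant flag curvature and examples}\label{sec:examples}

The expression in Corollary~\ref{cor:constant}(ii) is modelled on the Funk metric; see \cite{ShenBook} for its relation to $R$-flat sprays. The expression in (iii) is modelled on Bryant's construction \cite{Bryant} of projectively flat metrics from complex hypersurfaces.

\begin{proof}[Proof of Corollary~\ref{cor:constant}]
\emph{The case $K=0$.} By Theorem~\ref{thm:spray} we may take $G_F=G_\varphi$. Then $F(\gamma,\gamma')$ is a function $N(A,B)$ independent of $t$. Put $\tau=tN$ and write $\delta N=\ell_0\alpha+\ell_1\beta$. Then $k_1-tk_0=t\ell_1-t^2\ell_0$, so Lemma~\ref{lem:EL} gives $\ell_0=0$. This means $\partial N/\partial A=0$. For fixed $B$, the map $A\mapsto\gamma(0)$ is $C^1$-close to the identity, so the set of $A$ lying over a small ball about $0$ is connected. Hence $N$ depends only on $B$.

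Conversely, if $F=N(B)$, the same computation shows that the curves $\gamma$ are extremals of $F$. Then \eqref{eq:K} gives $K=0$.

\emph{The cases $K=\mp1$.} If $K=-1$, we may take $G_\varphi=G_F-Fy$, since this spray is $R$-flat. By Lemma~\ref{lem:proj}, $\frac{d}{dt}F=2F^2$ along $\gamma$. If $K=1$, take any $G_\varphi$ projectively related to $G_F$. The equation $u^3u''=1$ in \eqref{eq:K} implies $u^2=c_2t^2+2c_1t+c_0$ with $c_0c_2-c_1^2=1$. So there is a smooth function $\lambda_*(A,B)$, with values in $(0,\infty)$ or $\HH$ respectively, such that
\begin{equation}\label{eq:const}
F(\gamma,\gamma')=\partial_t\tau,\qquad \tau=-\tfrac12\log(\lambda_*-t)\quad\text{or}\quad\tau=\im\log(\lambda_*-t).
\end{equation}
At $t=0$ these are the formulas in (ii) and (iii).

Write $\delta\lambda_*=\ell_0\alpha+\ell_1\beta$. Then $k_1-tk_0$ is $-\frac12$ times, or the imaginary part of,
\[
\frac{\ell_1-t\ell_0}{\lambda_*-t}=\ell_0+\frac{\ell_1-\lambda_*\ell_0}{\lambda_*-t}.
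\]
By Lemma~\ref{lem:EL}, the Euler--Lagrange equation is thus equivalent to
\begin{equation}\label{eq:crossing}
\delta\lambda_*=\ell_0\nu,\qquad \nu=\alpha+\lambda_*\beta .
\end{equation}
Translation of the parameter is the variation $(\alpha,\beta)=(B,0)$. Hence $\ell_0B=-1$, $\gamma'=PB$ and $w'=\widehat PB$.

Put $e=\gamma(\lambda_*)$ in the real case and $e=w(\lambda_*)$ in the complex case. By \eqref{eq:jacobi},
\begin{equation}\label{eq:de}
\delta e=P(\lambda_*)(\nu+\delta\lambda_*\,B),
\end{equation}
with $\widehat P$ in place of $P$ in the complex case. Under \eqref{eq:crossing}, the map $\nu\mapsto\nu+(\ell_0\nu)B$ is the projection onto $\ker\ell_0$ along $B$. So the image of $de$ is a real, respectively complex, hyperplane transverse to the curve.

In the real case $e$ has constant rank $n-1$. It restricts to an immersion of the sphere $\{x=0,\ |y|=1\}$, on which $\alpha=0$. Near $x=0$ it therefore factors smoothly through this immersion. In the complex case $\ker de=\{\alpha,\beta\in\R B\}$ consists of the affine reparametrizations. Thus $e$ factors through an immersion of the slice $\{x\perp y,\ |y|=1,\ |x|\text{ small}\}$, and this immersion has complex tangent spaces. In both cases $\lambda_*$ is a crossing parameter.

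Conversely, let $\lambda_*$ be a crossing parameter. Transversal intersections are locally unique, so translating the parameter by $t_0$ replaces $\lambda_*$ by $\lambda_*-t_0$. Hence the function in (ii) or (iii) satisfies \eqref{eq:const}. Applying a conormal of the hypersurface to \eqref{eq:de} gives \eqref{eq:crossing}. So the curves $\gamma$ are extremals of $F$, and \eqref{eq:K} gives $K=-1$ or $K=1$.
\end{proof}

\begin{example}[Projectively flat metrics]
Suppose that the geodesics of $F$ are straight lines. In Section~\ref{sec:normal} we may then take $G=0$ and $z=a+\lambda b$, so that $\Gamma=0$, $v=0$ and $\varphi=0$. After a translation and a dilation of the coordinates, every smooth projectively flat Finsler metric, reversible or not, is thus locally
\begin{equation}\label{eq:flatF}
F(x,y)=\frac1\pi\,\mathrm{p.v.}\!\int_\R\frac{\psi_{\sgn t}(x+ty)-\psi(x)}{t^2}\,dt+df_x(y).
\end{equation}
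If $\psi_+=\psi_-$, the integral is even in $y$. Two different functions $\psi_\pm$ are therefore needed in \eqref{eq:flatF} whenever the odd part of $F$ is not linear in $y$.
\end{example}

\begin{example}[An open set of data]
Let $N$ be any Minkowski norm on $\R^n$, and choose $\chi\in C_c^\infty(1,\infty)$ with $\int\chi(t)\,dt/t=1$. Take
\[
\varphi=0,\qquad \psi_-=0,\qquad \psi_+(x)=\pi\chi(|x|)N(x),\qquad f=0.
\]
Then \eqref{eq:flatF} gives $F(0,y)=N(y)$, so $F$ is a Finsler metric near $0$. By the proof of Lemma~\ref{lem:bishop}, the function \eqref{eq:F} depends continuously in $C^\infty$ on the Schwartz pairs $\varphi$ and $\psi$. Hence all pairs sufficiently close to these in the Schwartz topology define strongly convex Finsler metrics of scalar flag curvature near the origin.
\end{example}

\end{document}
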